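# The best constants in Burkholder's square function inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burkholder found the best constant in ‖S(f)‖ₚ ≤ C‖f‖ₚ for 1 < p ≤ 2, and in ‖f‖ₚ ≤ C‖S(f)‖ₚ for p ≥ 2. We determine the best constants in all the remaining cases with 1 < p < ∞, for arbitrary real or Hilbert-space-valued martingales. They are given by the first zero of the unique solution of an explicit one-variable equation of Volterra type. In particular, the inequality ‖S(f)‖₄ ≤ (1+√2)^{1/2}‖f‖₄ holds and is sharp. For p = 4, the special function in the proof can be obtained from the cumulant construction of time–space harmonic polynomials of Solé and Utzet, applied to a quadratic variation.

## 1. Introduction

Let $f=(f_n)_{n\ge0}$ be a martingale with values in a separable Hilbert space, which we may take to be real. Put $d_0=f_0$, $d_k=f_k-f_{k-1}$, and

$$S_n(f)=\Big(\sum_{k=0}^n|d_k|^2\Big)^{1/2},\qquad S(f)=\sup_nS_n(f),\qquad \|f\|_p=\sup_n\|f_n\|_p .$$

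For $1<p<\infty$, let $\alpha_p$ and $\beta_p$ be the smallest constants such that, for all $f$,

$$\|S(f)\|_p\le\alpha_p\|f\|_p,\qquad \|f\|_p\le\beta_p\|S(f)\|_p .$$

### Previous results

Burkholder [1] proved in 1966 that these constants are finite. In 1988 he showed [2] that both are at most $\max\{p-1,(p-1)^{-1}\}$, and that

$$\alpha_p=(p-1)^{-1}\quad(1<p\le2),\qquad \beta_p=p-1\quad(p\ge2).$$

This left open $\alpha_p$ for $p>2$ and $\beta_p$ for $1<p<2$. To my knowledge, neither was known for any exponent in these ranges. The closest results are the following; see [7] for a general account.

* The constant $\alpha_p$ has order $\sqrt p$ as $p\to\infty$. For example, Garsia's estimates [5] and Doob's inequality give $\alpha_p\le\sqrt{2p}\,p/(p-1)$.
* At the endpoint $p=1$, Osękowski [6] proved the sharp inequality $\|f\|_1\le2\|S(f)\|_1$.
* Davis [3] solved the problem for continuous martingales, and Wang [10] solved it for conditionally symmetric ones. In those classes the constants are $1/\nu_p$ for $p>2$ and $\nu_p$ for $p<2$, where $\nu_p$ is the first positive zero of ${}_1F_1(-p/2;1/2;z^2/2)$.

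### New results

Fix $p\in(1,\infty)$ with $p\ne2$. For $L\ge z>0$ put

$$w(z,L)=\frac{L-z}{\sqrt{1+L^2}}\in[0,1),\qquad I(z)=\{L\ge z:\ w(z,L)\le z\}.$$

If $z<1$, then $I(z)=[z,\ell(z)]$ with $\ell(z)=2z/(1-z^2)$. If $z\ge1$, then $I(z)=[z,\infty)$, and we set $\ell(z)=\infty$. Define

$$Q_u(z,L)=\frac{(1+L^2)^{p/2}\,u(w(z,L))-u(z)}{L}.$$

We consider $C^1$ solutions of

$$
-u'(z)=\begin{cases}\displaystyle\max_{L\in I(z)}Q_u(z,L),&p>2,\\[2mm] \displaystyle\min_{L\in I(z)}Q_u(z,L),&p<2,\end{cases}
\qquad u(z)=1+O(z^2)\ \text{ as }z\downarrow0. \tag{E}
$$

The right-hand side involves only the values of $u$ on $[0,z]$.

**Theorem 1.** *Equation (E) has a unique solution $u_p$, on $[0,1)$ if $p>2$ and on $[0,\infty)$ if $1<p<2$. This solution has a first zero $z_p$, and*

$$\alpha_p=\frac1{z_p}\quad(2<p<\infty),\qquad\qquad \beta_p=z_p\quad(1<p<2).$$

*These constants are already best possible for real martingales that start at $0$ and have finitely many steps and values.*

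Together with [2], this determines both constants for every $1<p<\infty$. As in Davis's theorem, the answer is the first zero of a specified function. The next theorem makes it more explicit for $p>2$. For $k\ge1$, let $\rho_p(k)$ be the first positive zero of

$$F_k(z)={}_2F_1\Big(-\frac p2,-\frac1{2k};\frac12;-kz^2\Big).$$

**Theorem 2.**

(a) *$u_4(z)=1-2z^2-z^4$, and hence $\alpha_4=\sqrt{1+\sqrt2}$.*

(b) *For $p>2$ we have $\rho_p(k_p)\le z_p\le\rho_p(1)<1$, where $k_p=2/(1-\rho_p(1)^2)$.*

(c) *As $p\to\infty$, $\alpha_p=\sqrt p/\gamma+O(p^{-1/2})$. Here $\gamma\in(1.16,1.31)$ is the first zero of the unique solution of*

$$-g'(x)=\max_{x\le r\le2x}\frac{e^{r^2/2}g(r-x)-g(x)}r,\qquad g(x)=1+O(x^2). \tag{1}$$

For comparison, $\alpha_4\approx1.554$, while Burkholder's bound is $3$ and the constant for continuous martingales is $(3-\sqrt6)^{-1/2}\approx1.348$.

The general framework of the proof is Burkholder's special function method and its converse [2, 7]. What is new is the special function and its analysis.

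## 2. Time–space harmonic polynomials and the case p = 4

Define polynomials $\Gamma_n$ by

$$\sum_{n\ge0}\Gamma_n(x_1,\dots,x_n)\frac{\theta^n}{n!}=\exp\sum_{j\ge1}x_j\frac{\theta^j}{j!}.$$

Solé and Utzet [9] obtain polynomial martingales of a Lévy process by inserting the centered process and its negated higher cumulants into $\Gamma_n$. Their proof rests on two facts. The effect of a jump is cancelled exactly by its compensator, and differentiation in the first variable gives another harmonic polynomial.

Our special function for $p=4$ can be obtained by applying this construction to a quadratic variation. Consider the martingale with $|X_t|=\sqrt t$ that changes sign at rate $1/(4t)$. This is Parthasarathy's martingale, a member of the Azéma family [4]. Its quadratic variation has independent increments, with jumps of size $4t$ at rate $1/(4t)$, so its cumulants are $\kappa_j(t)=4^{j-1}t^j/j$. This suggests the definition

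$$P_n(x,s)=\Gamma_n\big(s-\kappa_1(x^2),-\kappa_2(x^2),\dots,-\kappa_n(x^2)\big).$$

The generating function of these polynomials is $\exp\big(\theta s-\int_0^{x^2}\frac{e^{4\theta r}-1}{4r}\,dr\big)$. It gives

$$P_n(-x,s+4x^2)=P_n(x,s)-2x\,\partial_xP_n(x,s),\qquad \partial_sP_n=nP_{n-1}. \tag{2}$$

We have $P_1=s-x^2$ and $P_2=s^2-2sx^2-x^4$. With $a=\sqrt2-1$, direct expansion shows that

$$P_2(x+d,s+d^2)-P_2(x,s)-d\,\partial_xP_2(x,s)=-2d^2(d+2x)^2, \tag{3}$$

$$P_2(x,s)-(2+\sqrt2)(a^2s^2-x^4)=(as-x^2)^2/a .$$

By (3), every real $L^4$ martingale satisfies $\mathbb EP_2(f_n,S_n^2)\le0$. The second identity then gives $a^2\,\mathbb ES_n^4\le\mathbb Ef_n^4$.

Identity (3) also shows that $u(z)=P_2(z,1)$ satisfies

$$Q_u(z,L)+u'(z)=-2L(2z-L)^2\qquad(p=4).$$

Since $2z\in I(z)$, this function solves (E). Its first zero is $\sqrt a$. Thus Theorem 2(a) follows from Theorem 1.

For general $p$ we keep the first identity in (2), but replace the jump $-2x$ by an optimally chosen jump $-L$:

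$$U(x-L,s+L^2)=U(x,s)-L\,U_x(x,s).$$

For $U(x,s)=s^{p/2}u(|x|/\sqrt s)$, this is equation (E). The second identity in (2) also has a counterpart: $U_s$ is harmonic for the same jumps. This is identity (6) below, and it supplies the monotonicity on which the proof depends.

## 3. The function $u_p$

Throughout, $\sigma=\operatorname{sgn}(p-2)$. We write "ext" for the extremum in (E), and call $L$ *optimal at $z$* if it attains that extremum.

**Lemma 3.** *Equation (E) has a unique solution on $[0,1)$. As $z\downarrow0$,*

$$u(z)=1-\tfrac p2z^2+O(z^4),\qquad u'(z)=O(z). \tag{4}$$

*Proof.* Fix $b<1$. Choose $C$ such that $(1+L^2)^{p/2}\le1+Cz^2$ whenever $0<z\le b$ and $L\in I(z)$. The continuous functions $v=1+O(z^2)$ on $[0,b]$ form a complete metric space under

$$\|v_1-v_2\|=\sup_{0<z\le b}\frac{|v_1(z)-v_2(z)|}{z^2e^{Cz^2}}.$$

For such $v$, the function $\operatorname{ext}_LQ_v(z,L)$ is continuous and $O(z)$. Hence

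$$\Phi v(z)=1-\int_0^z\operatorname*{ext}_{L\in I(t)}Q_v(t,L)\,dt$$

maps the space into itself. Its fixed points are exactly the solutions of (E) on $[0,b]$.

For $L\in I(z)$ we have $w\le\min(z,L-z)$, so $z^2+w^2\le z(z+w)\le zL$. Therefore

$$|Q_{v_1}(z,L)-Q_{v_2}(z,L)|\le z(1+Cz^2)e^{Cz^2}\|v_1-v_2\|=\tfrac12\big(z^2e^{Cz^2}\big)'\,\|v_1-v_2\|.$$

So $\Phi$ is a contraction with constant $1/2$. This proves existence, uniqueness and $u'=O(z)$.

For $v_0=1-pz^2/2$, expansion gives $Q_{v_0}(z,L)=pz+O(z^3)$, uniformly in $L\in I(z)$. Thus $\Phi v_0-v_0=O(z^4)$. On each smaller interval $[0,b']$, with the same $C$, we get $\|u-v_0\|\le2\|\Phi v_0-v_0\|=O(b'^2)$. Evaluating at $b'$ proves (4). ∎

Given $u$, put

$$U(x,s)=s^{p/2}u(|x|/\sqrt s)\quad(s>0),\qquad m(z)=\tfrac12\big(pu(z)-zu'(z)\big).$$

Then $U$ is $C^1$ and $U_s(x,s)=s^{p/2-1}m(|x|/\sqrt s)$. Where $u''(z)$ exists, $U_x$ is differentiable at $(z,1)$, and

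$$\partial_sU_x(z,1)=m'(z)=\tfrac12\big((p-1)u'(z)-zu''(z)\big).$$

By homogeneity, (E) says that the function

$$G(x,s,L)=U(x,s)-LU_x(x,s)-U(x-L,s+L^2)$$

satisfies

$$\sigma G(x,s,L)\ge0\quad\text{if}\quad 0<x\le L\ \text{ and }\ \frac{L-x}{\sqrt{s+L^2}}\le\frac x{\sqrt s}, \tag{5}$$

as long as $x/\sqrt s$ lies in the interval where $u$ solves (E). Equality holds when $L/\sqrt s$ is optimal at $x/\sqrt s$.

**Lemma 4.** *Let $u$ be a positive solution of (E) on $[0,b)$. Suppose that the optimal $L$ are bounded on compact subsets of $(0,b)$, which is automatic if $b\le1$. Then $u'$ is locally Lipschitz on $(0,b)$. For almost every $z$ and every $L$ optimal at $z$,*

$$m(z)-Lm'(z)=(1+L^2)^{p/2-1}m(w(z,L)), \tag{6}$$

$$u''(z)+2m(z)=2Lm'(z). \tag{7}$$

*Moreover, $u$ is strictly decreasing and concave, $m>0$, and $\sigma m'\le0$ almost everywhere.*

*Proof.* **Regularity.** Locally in $z$, and for large $M$, the extremum may be taken over

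$$L=z+\theta\big(\min(\ell(z),M)-z\big),\qquad 0\le\theta\le1.$$

Since $u$ is $C^1$, the corresponding quotients $Q_u$ are Lipschitz in $z$, uniformly in $\theta$. Hence so is their extremum $-u'$.

**The endpoint $\ell(z)$ is never optimal.** Suppose that $z<1$ and that $L=\ell(z)$ is optimal. Put $r=\sqrt{1+L^2}>1$. Then $w=z$ and $1+zL=r$, so $\partial_Lw=(1+zL)/r^3=r^{-2}$. The equality $G(z,1,L)=0$ reads $-Lu'(z)=(r^p-1)u(z)$. Consequently, with $\tau=\log r$,

$$
\begin{aligned}
L\,\partial_LG(z,1,L)&=u(z)\big[(r^p-1)(1+r^{p-2})-p(r^2-1)r^{p-2}\big]\\
&=2u(z)\,r^{p-1}\big[\sinh((p-1)\tau)-(p-1)\sinh\tau\big].
\end{aligned}
$$

Since $\sinh$ is strictly convex on $[0,\infty)$ and vanishes at $0$, the last bracket is nonzero and has sign $\sigma$. So $\sigma G(z,1,\cdot)<0$ just to the left of $\ell(z)$, contradicting (5).

**The identities.** Suppose that $u''(z)$ exists and that $L$ is optimal at $z$. We have just shown that $w(z,L)<z$. Therefore the two curves

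$$t\mapsto(z,\,1+t,\,L),\qquad t\mapsto\big(z+t,\ 1+L^2-(L+t)^2,\ L+t\big)$$

satisfy the constraints in (5) for all small $t$ of either sign. This includes the case $L=z$. Along each curve $\sigma G$ has a minimum at $t=0$, so its derivative there vanishes.

The first curve gives (6). Along the second curve the last term of $G$ is constant, and the derivative of $G$ is $-L(u''+2m-2Lm')$. This gives (7).

**Concavity and positivity.** Combining (6) and (7), we obtain

$$u''(z)=-2(1+L^2)^{p/2-1}m(w(z,L))\quad\text{a.e.} \tag{8}$$

We have $m(0)=p/2$. If $m$ had a first zero $z_1<b$, then (8) would give $u'(z_1)<0$, and so $m(z_1)>pu(z_1)/2>0$, a contradiction. Thus $m>0$, and (8) gives $u''<0$ a.e. and $u'<0$ on $(0,b)$.

**Monotonicity of $m$.** Let $h=(\sigma m')_+$. Since $m>0$, identity (6) gives

$$\sigma Lm'(z)\le\sigma\big(m(z)-m(w)\big).$$

As $w\le z\le L$, it follows that

$$h(z)\le\frac1z\int_0^zh(t)\,dt\quad\text{a.e.} \tag{9}$$

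By (4), $m=p/2+O(z^2)$, so (6) gives $m'=O(z)$ a.e. near $0$. Thus on any $(0,b']$ with $b'<b$ we have $h(z)\le Az$ a.e., for some $A$. Inequality (9) improves this to $h(z)\le Az/2$. Iterating gives $h=0$ a.e. ∎

**Lemma 5.** *If $p>2$, then $u$ has a first zero $z_p<1$. If $p<2$, then $u$ extends uniquely to a solution on $[0,\infty)$, and this solution has a first zero $z_p>1$. In both cases Lemma 4 applies on $[0,z_p)$, and $u'(z_p)<0$.*

*Proof.* Let $v=1-z^2$ and $W=e^{-z^2/2}(u'v-uv')$. Then $W(0)=0$ and $(u/v)'=e^{z^2/2}W/v^2$. By (7), $u''-zu'+pu=2Lm'$. So, as long as $z<1$ and $u$ has not vanished,

$$\sigma W'=\sigma e^{-z^2/2}\,v\,\big(2Lm'-(p-2)u\big)<0\quad\text{a.e.}$$

Let $p>2$. If $u$ were positive on $[0,1)$, we would have $(u/v)'\le-c(1-z)^{-2}$ near $1$, for some $c>0$. This forces $u/v\to-\infty$, a contradiction.

Let $p<2$. Then $u/v$ increases, so $u$ has no zero in $[0,1)$. Also $(u/v)'\ge c(1-z)^{-2}$ near $1$, for some $c>0$. Hence the decreasing function $u$ has a limit $u(1)>0$.

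Since $w<1$ always, the values of $u$ already constructed define

$$\Psi(z,y)=\min_{L\in I(z)}\frac{(1+L^2)^{p/2}u(w(z,L))-y}{L},\qquad z>0,\ y\in\mathbb R.$$

The quotient is at least $u(1)L^{p-1}-|y|/L$, and $p>1$. So the minimum is attained, and the minimizers are locally bounded in $(z,y)$. It follows that $\Psi$ is continuous. It is also Lipschitz in $y$ with constant $1/z$.

The ordinary differential equation $u'=-\Psi(z,u)$ therefore extends $u$ uniquely to a $C^1$ solution of (E) on $[0,\infty)$. By Lemma 4, $u$ is concave and strictly decreasing while it is positive. Hence it has a first zero.

In both cases, concavity gives $u'(z_p)<0$. ∎

## 4. Proof of the inequalities

We now discard the values of $u$ beyond $z_p$ and redefine

$$u(z)=K(z_p^p-z^p)\quad(z\ge z_p),\qquad K=-\frac{u'(z_p)}{p\,z_p^{p-1}}>0.$$

From here on, $U$ and $m$ refer to this function. It is $C^1$, and (5) remains valid for $x/\sqrt s\le z_p$.

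The right-hand side of (8) is bounded on $(0,z_p)$: if $p>2$ then $L\le\ell(z_p)<\infty$, and if $p<2$ then $(1+L^2)^{p/2-1}\le1$. So $U_x$ is locally Lipschitz on $\mathbb R\times(0,\infty)$.

The function $m$ is a positive constant on $[z_p,\infty)$. Therefore

$$m>0\quad\text{and}\quad\sigma m\ \text{is nonincreasing on }[0,\infty). \tag{10}$$

**Lemma 6.** *We have $\sigma u(1)<0$, the function $s\mapsto\sigma U(x,s)$ is convex, and*

$$\sigma U(x,s)\ge\sigma K\big(z_p^ps^{p/2}-|x|^p\big). \tag{11}$$

*Proof.* The first claim follows from the position of $z_p$ relative to $1$.

By (10), both factors in $U_s=s^{p/2-1}m(|x|/\sqrt s)$ are positive. Both are nondecreasing in $s$ if $p>2$, and both are nonincreasing if $p<2$. This proves convexity.

Finally, $(u'/z^{p-1})'=-2m'/z^p$, so $\sigma u'/z^{p-1}$ is nondecreasing. Hence $\sigma u'(z)\le-\sigma Kpz^{p-1}$ on $(0,z_p]$. Integrating from $z$ to $z_p$ gives (11) for $|x|\le z_p\sqrt s$. Elsewhere (11) is an equality. ∎

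Equation (E) controls only certain jumps. The main step is to show that it then controls all of them.

**Proposition 7.** *For all $x,d\in\mathbb R$ and $s>0$,*

$$\sigma\big[U(x,s)+d\,U_x(x,s)-U(x+d,s+d^2)\big]\ge0. \tag{12}$$

*Proof.* We fix the end point $(y,t)$ of the jump and vary its starting point. By symmetry we may assume $y\le0$. For $x\in J=(y-\sqrt t,\,y+\sqrt t)$ put

$$d=y-x,\qquad s=t-d^2,\qquad\zeta=x/\sqrt s,$$

$$T(x)=\sigma\big[U(x,s)+d\,U_x(x,s)-U(y,t)\big].$$

We must show that $T\ge0$ on $J$. The function $T$ is locally Lipschitz, and $T(y)=0$.

The derivative $\zeta'=(t-yd)/s^{3/2}$ vanishes at most once. So statements valid for almost every $\zeta$ are valid for almost every $x$. The chain rule gives

$$T'(x)=\sigma d\,\big(U_{xx}+2U_s+2d\,\partial_sU_x\big)(x,s)\quad\text{a.e.}$$

*Outer region $|\zeta|>z_p$.* Here $\partial_sU_x=0$ and

$$U_{xx}+2U_s=Kp\,s^{p/2-1}\big(z_p^p-(p-1)|\zeta|^{p-2}\big).$$

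If $p>2$, then $z_p<1$ and $(p-1)|\zeta|^{p-2}\ge z_p^{p-2}\ge z_p^p$. If $p<2$, then $z_p>1$ and $(p-1)|\zeta|^{p-2}\le1\le z_p^p$. In both cases

$$d\cdot T'(x)\le0. \tag{13}$$

*Inner region $0<|\zeta|<z_p$.* Choose $L$ optimal at $|\zeta|$, and put $\Lambda=L\sqrt s\ge|x|$. By (7) and (10),

$$T'(x)=-A\,d\,(\Lambda+d\operatorname{sgn}x),\qquad A=-2\sigma s^{(p-3)/2}m'(|\zeta|)\ge0. \tag{14}$$

**The range $x\le0$.** In the inner region, $\Lambda+d\operatorname{sgn}x=\Lambda+x-y\ge0$. So (13) holds almost everywhere on $J\cap(-\infty,0]$. On this interval $T$ is therefore smallest at $x=y$, where it vanishes.

**The range $x>0$.** This range is nonempty only if $\eta:=|y|/\sqrt t<1$. On it, $d<0$ and $\zeta$ increases strictly from $0$ to $\infty$. The normalized jump $\tilde L=|d|/\sqrt s$ satisfies $\tilde L\ge\zeta$ and $w(\zeta,\tilde L)=\eta$. There are three zones.

1. If $\zeta<\min(\eta,z_p)$, then $\tilde L>\ell(\zeta)$, so $\Lambda+d<0$. By (14), $T'\le0$ a.e.
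2. If $\eta\le\zeta\le z_p$, then $\tilde L\in I(\zeta)$. By (5), $T\ge0$.
3. If $\zeta>z_p$, then $T'\ge0$ by (13).

When $\eta\le z_p$, these three facts give $T\ge0$ on the whole range.

When $\eta>z_p$, we have $z_p<1$, so $\sigma=1$. The first and third facts show that $T$ is smallest where $\zeta=z_p$. At that point $U(x,s)=0$ and $d\,U_x(x,s)>0$, while $U(y,t)<0$. Hence $T>0$ there. ∎

**Extension to Hilbert space.** For vectors $x,d$ and $s>0$, we claim that

$$\sigma U(|x+d|,s+|d|^2)\le\sigma U(|x|,s)+\sigma U_x(|x|,s)\,\langle x/|x|,d\rangle, \tag{15}$$

where the last term is read as $0$ if $x=0$. For $x=0$ this is (12), because $U_x(0,s)=0$.

Otherwise put $r=|x|$, $R=|x+d|$ and $c=\langle x/r,x+d\rangle\in[-R,R]$. The right side of (15) minus the left side equals

$$\sigma\big[U(r,s)+(c-r)U_x(r,s)-U(R,\ s+r^2+R^2-2rc)\big].$$

By Lemma 6, this is a concave function of $c\in[-R,R]$. By (12), it is nonnegative at $c=\pm R$. This proves (15).

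**The inequalities of Theorem 1.** We may assume that every $d_k$ is in $L^p$, since otherwise both norms are infinite. We have

$$|U|\le C(|x|+\sqrt s)^p,\qquad |U_x|\le C(|x|+\sqrt s)^{p-1},$$

so all the terms below are integrable.

Let $\delta>0$, and apply (15) with $(x,s,d)=(f_{k-1},\,\delta+S_{k-1}^2,\,d_k)$. The last term has expectation zero. Summing over $k$ and using (11), we get

$$\sigma K\,\mathbb E\big[z_p^p(\delta+S_n^2)^{p/2}-|f_n|^p\big]\le\sigma\,\mathbb EU(|f_n|,\delta+S_n^2)\le\sigma\,\mathbb EU(|f_0|,\delta+|f_0|^2).$$

As $\delta\downarrow0$, the right-hand side tends to $\sigma u(1)\,\mathbb E|f_0|^p\le0$. Letting $n\to\infty$ then gives

$$z_p\|S(f)\|_p\le\|f\|_p\quad(p>2),\qquad\|f\|_p\le z_p\|S(f)\|_p\quad(1<p<2).$$

## 5. Sharpness

Let $\mathcal M$ be the class of real martingales $g$ that start at $0$ and have finitely many steps and values. Write $g_\infty$ for the final value.

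Suppose that the constant can be improved on $\mathcal M$. Then there is $c_0>0$ with $\sigma(c_0-z_p)>0$ such that

$$\sigma\big(c_0\|S(g)\|_p-\|g_\infty\|_p\big)\le0\qquad(g\in\mathcal M). \tag{16}$$

Choose $c$ strictly between $z_p$ and $c_0$, and define

$$B(x,s)=\sup_{g\in\mathcal M}\ \sigma\,\mathbb E\Big[c^p\big(s+S(g)^2\big)^{p/2}-|x+g_\infty|^p\Big].$$

**Properties of $B$.** The function $B$ is finite. Indeed, by (16), the quantity under the supremum is at most

* $c^p(\sqrt s+N/c_0)^p-(N-|x|)_+^p$ with $N=\|g_\infty\|_p$, if $p>2$;
* $(|x|+c_0N)^p-c^pN^p$ with $N=\|S(g)\|_p$, if $p<2$.

Each expression is bounded above for $N\ge0$. If $p<2$, then (16) also gives $B(0,1)\le c_0^p-c^p<0$.

The function $B$ is even in $x$ and satisfies $B(ax,a^2s)=a^pB(x,s)$ for $a>0$. It is lower semicontinuous, being a supremum of continuous functions. Taking $g=0$ shows that $B(z,1)\ge\sigma(c^p-z^p)$ for $z\ge0$.

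For every centered two-valued random variable $\xi$,

$$B(x,s)\ge\mathbb EB(x+\xi,s+\xi^2). \tag{17}$$

To see this, take $\xi$ as the first step, and continue from each of its values with a nearly optimal martingale.

**A contact point.** If $p>2$, choose $\lambda\in(0,1)$ with $z_p/\lambda<c$. If $p<2$, choose $\lambda>1$ with $\lambda^2c<z_p$. Put

$$\mu=\inf_{0\le z<z_p/\lambda}\frac{B(z,1)}{u(\lambda z)}.$$

If $p>2$, the numerator is bounded below by a positive constant, and the denominator tends to $0$ at the right endpoint. So the infimum is attained at some $z_0$, and $\mu>0$.

If $p<2$, the ratio is negative at $0$ and nonnegative for $z\ge c$. So the infimum is attained at some $z_0<c$, and $\mu<0$.

In both cases $\mu(1-\lambda)>0$, and

$$B(x,s)\ge\mu\,U(\lambda x,s)\quad\text{whenever }\lambda|x|<z_p\sqrt s, \tag{18}$$

with equality at $(z_0,1)$.

**The case $z_0=0$.** Use (17) with $\xi=\pm\delta$. By (18) and (4),

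$$\mu\ge\mu\,U(\lambda\delta,1+\delta^2)=\mu+\tfrac p2\,\mu(1-\lambda^2)\delta^2+O(\delta^4).$$

This is false for small $\delta>0$.

**The case $z_0>0$.** Put $z=\lambda z_0$, let $L$ be optimal at $z$, and put $h=L/\lambda$. Let $\xi$ be centered with values $\delta$ and $-h$.

For small $\delta>0$, both points $(z_0+\xi,1+\xi^2)$ lie in the region where (18) holds. This is clear for $\xi=\delta$. For $\xi=-h$ it follows from

$$\frac{\lambda|z_0-h|}{\sqrt{1+h^2}}=\frac{L-z}{\sqrt{1+L^2/\lambda^2}}\le\max(1,\lambda)\,w(z,L)\le\max(1,\lambda)\,z<z_p.$$

So (17) and (18) give

$$\mu(h+\delta)\,u(z)\ge\mu\big[h\,U(z+\lambda\delta,1+\delta^2)+\delta\,U(z-L,1+h^2)\big].$$

Subtract $\mu h\,u(z)$, divide by $\delta$, and let $\delta\downarrow0$. Since $L$ is optimal, $u(z)-Lu'(z)=U(z-L,1+L^2)$. We obtain

$$\mu\big[U(z-L,1+h^2)-U(z-L,1+L^2)\big]\le0.$$

But $U_s>0$ by (10), and $\mu(h-L)>0$. So the left side is strictly positive. This contradiction completes the proof of Theorem 1. ∎

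## 6. Proof of Theorem 2

Part (a) was proved in Section 2. Let $p>2$.

**Part (b).** Put

$$D_kv=(1+kz^2)v''-\big(1+k(p-1)\big)zv'+pv.$$

The hypergeometric equation gives $D_kF_k=0$, with $F_k(0)=1$ and $F_k'(0)=0$. For a suitable positive integrating factor $\omega$,

$$\big(\omega\,(v'F_k-vF_k')\big)'=\frac{\omega\,F_k\,D_kv}{1+kz^2}. \tag{19}$$

Suppose that $v(0)=1$ and $v'(0)=0$. By (19), up to the first zero of $F_k$, the inequality $D_kv\ge0$ implies $v\ge F_k$, and $D_kv\le0$ implies $v\le F_k$.

For $v=1-z^2$ we have $D_1v=(p-2)(1+z^2)>0$. If $F_1$ were positive on $[0,1)$, then integrating (19) over $[0,1]$ would give $-2F_1(1)>0$, which is impossible. Hence $\rho_p(1)<1$.

By (7), almost everywhere on $(0,z_p)$,

$$D_ku=2(L-kz)\,m',\qquad m'\le0,\qquad z\le L\le\frac{2z}{1-z_p^2}.$$

Thus $D_1u\le0$, which gives $z_p\le\rho_p(1)$. It follows that $L\le k_pz$. Hence $D_{k_p}u\ge0$, which gives $\rho_p(k_p)\le z_p$.

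**Part (c).** Put $\varepsilon=1/p\le1/8$. For $0\le x\le2$ let $g_\varepsilon(x)=u_p(x\sqrt\varepsilon)$, where $u_p$ is the unmodified solution from Lemma 3. Equation (E) becomes

$$-g_\varepsilon'(x)=\max_{0\le\theta\le1}\frac{R_\varepsilon\,g_\varepsilon(w_\varepsilon)-g_\varepsilon(x)}{r_\varepsilon},$$

where

$$r_\varepsilon=(1-\theta)x+\frac{2\theta x}{1-\varepsilon x^2},\qquad R_\varepsilon=(1+\varepsilon r_\varepsilon^2)^{1/(2\varepsilon)},\qquad w_\varepsilon=\frac{r_\varepsilon-x}{\sqrt{1+\varepsilon r_\varepsilon^2}}.$$

For $\varepsilon=0$, with $R_0=e^{r_0^2/2}$, this is equation (1).

We have $w_\varepsilon\le\min(x,r_\varepsilon-x)$ and $R_\varepsilon\le1+Cx^2$, with $C$ independent of $\varepsilon$. So the proof of Lemma 3 shows that the associated integral operators $\Phi_\varepsilon$, $0\le\varepsilon\le1/8$, are contractions with constant $1/2$ in one common metric. In particular (1) has a unique solution $g$, and $g'=O(x)$. For $\varepsilon=0$ the same argument works on every bounded interval.

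Uniformly in $\theta$,

$$r_\varepsilon-r_0=O(\varepsilon x^3),\qquad w_\varepsilon-w_0=O(\varepsilon x^3),\qquad R_\varepsilon-R_0=O(\varepsilon x^4).$$

Hence the quotients defining $\Phi_\varepsilon g$ and $\Phi_0g$ differ by $O(\varepsilon x^3)$, and

$$\|g_\varepsilon-g\|\le2\|\Phi_\varepsilon g-\Phi_0g\|=O(\varepsilon). \tag{20}$$

Next we locate the zeros. By continuous dependence on parameters in the rescaled equation $D_kF_k=0$,

$$F_k(x/\sqrt p)\longrightarrow H_k(x):={}_1F_1\Big(-\frac1{2k};\frac12;\frac{kx^2}2\Big),$$

locally uniformly in $x\ge0$ and $k\ge1$. As a power series in $x^2$, the function $H_k$ has all its nonconstant coefficients negative. So it has exactly one positive zero $\gamma_k$, and this zero is simple.

It follows that $\sqrt p\,\rho_p(1)\to\gamma_1$, that $k_p\to2$, and that $\sqrt p\,\rho_p(k_p)\to\gamma_2$. By (b), the numbers $\sqrt p\,z_p$ stay bounded, and all their limit points lie in $[\gamma_2,\gamma_1]$. By (20), each limit point is a zero of $g$. So $g$ has a first zero $\gamma\le\gamma_1$, provided $\gamma_1<2$, which is checked below.

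On each compact subinterval of $[0,\gamma)$, the functions $g_\varepsilon$ are positive for small $\varepsilon$, and hence concave by Lemma 4. So $g$ is concave on $[0,\gamma]$, and $g'(\gamma)\le-1/\gamma<0$. Now (20) gives

$$\sqrt p\,z_p=\gamma+O(1/p).$$

This is the stated expansion of $\alpha_p$, and it shows that $\gamma_2\le\gamma\le\gamma_1$.

It remains to bound $\gamma_1$ and $\gamma_2$. With $t=1.31^2/2$,

$$H_1(1.31)\le1-t-\frac{t^2}6-\frac{t^3}{30}<0.$$

With $t=1.16^2$, bounding the tail by a geometric series,

$$H_2(1.16)\ge1-\frac t2-\frac{t^2}8-\frac{7t^3}{240}-\frac{11\,t^4}{1920\,(1-t/5)}>0.$$

Therefore $1.16<\gamma_2\le\gamma\le\gamma_1<1.31$. ∎

## 7. Continuous time

**Corollary 8.** *Let $X$ be a real càdlàg martingale with $X_t\in L^p$, and use the convention $[X]_0=X_0^2$. Then*

$$\big\|[X]_t^{1/2}\big\|_p\le z_p^{-1}\|X_t\|_p\quad(p>2),\qquad\|X_t\|_p\le z_p\big\|[X]_t^{1/2}\big\|_p\quad(1<p<2),$$

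*and both constants are best possible. In particular, $\mathbb E[X]_t^2\le(3+2\sqrt2)\,\mathbb EX_t^4$ is sharp.*

*Proof.* Let $S_\pi(X)$ be the square function of $X$ along a finite partition $\pi$ of $[0,t]$. As the mesh tends to $0$, $S_\pi(X)^2\to[X]_t$ in probability [8, Chapter II].

The variables $S_\pi(X)^p$ are uniformly integrable. Indeed, given $\delta>0$, choose a bounded martingale $Y$ with $\|X_t-Y_t\|_p<\delta$. Then $S_\pi(X)\le S_\pi(Y)+S_\pi(X-Y)$. The first term is bounded in $L^{2p}$ uniformly in $\pi$, and the second has $L^p$ norm at most $\alpha_p\delta$.

So the inequalities of Theorem 1 pass to the limit. They are sharp because discrete martingales are a special case. ∎

## References

1. D. L. Burkholder, Martingale transforms, *Ann. Math. Statist.* 37 (1966), 1494–1504.
2. D. L. Burkholder, Sharp inequalities for martingales and stochastic integrals, *Astérisque* 157–158 (1988), 75–94.
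3. B. Davis, On the $L^p$ norms of stochastic integrals and other martingales, *Duke Math. J.* 43 (1976), 697–704.
4. M. Émery, On the Azéma martingales, *Séminaire de Probabilités XXIII*, Lecture Notes in Math. 1372, Springer, 1989, 66–87.
5. A. M. Garsia, *Martingale Inequalities: Seminar Notes on Recent Progress*, Benjamin, 1973.
6. A. Osękowski, Two inequalities for the first moments of a martingale, its square function and its maximal function, *Bull. Pol. Acad. Sci. Math.* 53 (2005), 441–449.
7. A. Osękowski, *Sharp Martingale and Semimartingale Inequalities*, Monografie Matematyczne 72, Birkhäuser, 2012.
8. P. Protter, *Stochastic Integration and Differential Equations*, 2nd ed., Springer, 2004.
9. J. L. Solé and F. Utzet, Time–space harmonic polynomials relative to a Lévy process, *Bernoulli* 14 (2008), 1–13.
10. G. Wang, Sharp square-function inequalities for conditionally symmetric martingales, *Trans. Amer. Math. Soc.* 328 (1991), 393–419.
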